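\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Quotients of Subsets of $\ell_p$]{Lipschitz and Coarse Quotients of Subsets of $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\ell_q$ is a Lipschitz quotient of a subset of $\ell_p$ whenever $1<q<p<\infty$, and that $L_q$, $1<q<2$, is a Lipschitz quotient of a subset of Hilbert space. This completes the classification of the Lipschitz and coarse subquotients within the reflexive $\ell_p$ and $L_p$ scales. We also obtain a converse to a theorem of Mendel and Naor: a separable complete geodesic space is Markov convex for some exponent if and only if it is a Lipschitz quotient of a subset of some $\ell_q$, $1<q<\infty$. Among separable Banach spaces this condition characterizes super-reflexivity.
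\end{abstract}

\maketitle

\section{Introduction}

A linear quotient of a subspace of a Banach space $X$ keeps much of the structure of $X$. It is Hilbertian if $X$ is, it has every type that $X$ has, and if $X=\ell_p$ it cannot be isomorphic to $\ell_q$ with $q\neq p$. The nonlinear counterpart of this notion rests on the Lipschitz quotient mappings of Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{BJLPS} and on the coarse quotient mappings of Zhang \cite{Zhang}.

\begin{definition}
Let $X$ and $Y$ be metric spaces, and write $B(x,r)$ for closed balls. We call $Y$ a \emph{Lipschitz subquotient} of $X$ if there are a set $S\subset X$, a Lipschitz surjection $f:S\to Y$ and $C>0$ such that
$$B(f(x),r)\subset f(B(x,Cr)\cap S)\qquad(x\in S,\ r>0).$$

We call $Y$ a \emph{coarse subquotient} of $X$ if some nonempty $S\subset X$ carries a coarse quotient mapping $f:S\to Y$ that is Lipschitz for large distances. This means that there are $C,K\geq0$ with $d(f(x),f(x'))\leq Cd(x,x')+C$ on $S$, and that for each $r>0$ there is $R>0$ such that, for all $x\in S$, every point of $B(f(x),r)$ is within $K$ of a point of $f(B(x,R)\cap S)$.
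\end{definition}

Every Lipschitz subquotient is a coarse subquotient. Johnson, Lindenstrauss, Preiss and Schechtman \cite{JLPStree} showed that all separable complete geodesic spaces are Lipschitz quotients of $\ell_1$. For $p>1$, earlier work has concentrated on obstructions. Mendel and Naor \cite{MN} proved that Markov convexity passes to Lipschitz subquotients, so $L_q\equiv L_q[0,1]$ is not a Lipschitz subquotient of $L_p$ when $2\leq p<q$. The fork argument of Lima and Randrianarivony \cite{LR} shows that $\ell_q$ is not a Lipschitz subquotient of $\ell_p$ when $1<p<q$, and Zhang \cite{Zhang} extended this to coarse subquotients. Quantitative versions appear in \cite{DKLR,BZ,Zhang2}.

These results leave open what happens for $q<p$ and, more generally, whether convexity is the only obstruction. The basic case is whether a Banach space that is a Lipschitz subquotient of Hilbert space must be Hilbertian. If the mapping is defined on the whole Hilbert space, the answer is yes \cite{BJLPS}, even in the coarse category \cite[Corollary 3.5]{Zhang}. Similarly, $\ell_2$ is not a Lipschitz quotient of the whole of $\ell_p$ for $p>2$ \cite{JLPSdiff}. To our knowledge the questions for subsets have not been answered before. We prove the following, where $1<p,q<\infty$.
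\begin{itemize}
\item $\ell_q$ is a Lipschitz subquotient of $\ell_p$ if and only if $q\leq p$, and $L_q$ is a Lipschitz subquotient of $L_p$ if and only if $q\leq\max\{p,2\}$. The same holds for coarse subquotients. In particular, $L_q$ is a Lipschitz subquotient of $\ell_2$ for $1<q<2$.
\item A separable complete geodesic space is Markov convex for some exponent if and only if it is a Lipschitz subquotient of some $\ell_q$.
\item A separable $p$-convex Banach space is a Lipschitz subquotient of $\ell_q$ for every $q>p$. Hence the separable super-reflexive spaces are exactly the Banach spaces that are Lipschitz subquotients of some $\ell_q$.
\end{itemize}
The second statement has a predecessor for trees, where Lee, Naor and Peres \cite{LNP} showed that Markov convexity governs bi-Lipschitz embeddability into $L_p$.

Our method has points of resemblance with the arguments of \cite{Zhang}. There a quotient mapping is used to lift chains of points one step at a time and to lift forks. Also, Lemma 2.6 of that paper, which is credited to Johnson, builds a quotient mapping by assigning a new point to every request for a lift. We assign a new point to every finite sequence of requests. These points form a tree, as in \cite{JLPStree}, and the task is to place the tree in $\ell_p$ so that its forks open at least as widely as they do in $Y$.

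In Section 2 we recall the known obstructions and prove our main tool: it suffices to lift paths with bounded \emph{average} speed, and to separate them only \emph{most} of the time. In Section 3 we construct such lifts for $\ell_q$ and $L_q$ from the Hardy--Littlewood maximal inequality. In Section 4 we construct them from uniform convexity and from Markov convexity.

\section{Lifting of paths}

We first record the known results that we use. Banach spaces are real. For $2\leq p<\infty$, a Banach space is \emph{$p$-convex} if it has an equivalent norm for which, with some $K\geq1$,
\begin{equation}\label{pconvex}
\Big\|\frac{x+y}{2}\Big\|^p+K^{-p}\Big\|\frac{x-y}{2}\Big\|^p\leq\frac{\|x\|^p+\|y\|^p}{2}
\end{equation}
for all $x,y$. The spaces $\ell_p$ and $L_p$, $1<p<\infty$, are $\max\{p,2\}$-convex, and they are not $r$-convex for $r<p$.

\begin{definition}[\cite{LNP,MN}]
Let $1\leq p<\infty$. A metric space $Y$ is \emph{Markov $p$-convex} with constant $\Pi$ if for every Markov chain $(\xi_j)_{j\in\Z}$ and every mapping $g$ from its state space to $Y$,
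\begin{equation}\label{markov}
\sum_{i\geq0}\sum_{j\in\Z}\frac{\E\,d\big(g(\xi_j),g(\tilde\xi_j(j-2^i))\big)^p}{2^{ip}}
\leq\Pi^p\sum_{j\in\Z}\E\,d\big(g(\xi_j),g(\xi_{j-1})\big)^p.
\end{equation}
Here $\tilde\xi(s)$ is a copy of the chain that equals $\xi$ up to time $s$ and evolves independently afterwards.
\end{definition}

\begin{theorem}\label{known}\mbox{}
\begin{enumerate}
\item[(a)] \cite{Pisier} A Banach space is super-reflexive if and only if it is $p$-convex for some $p$.
\item[(b)] \cite{LNP,MN} For $p\geq2$, a Banach space is $p$-convex if and only if it is Markov $p$-convex.
\item[(c)] \cite{MN} A Lipschitz subquotient of a Markov $p$-convex metric space is Markov $p$-convex.
\item[(d)] \cite[Theorem 4.3]{Zhang} If $1<p<q<\infty$, then $\ell_q$ is not a coarse subquotient of $\ell_p$.
\end{enumerate}
\end{theorem}

The ultrapower argument of \cite[Theorem 3.3]{Zhang} transfers (c) to the coarse category.

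\begin{proposition}\label{ultra}
If a Banach space $Y$ is a coarse subquotient of a $p$-convex Banach space $X$, then $Y$ is $p$-convex.
\end{proposition}

\begin{proof}
Let $f:S\to Y$ and $K$ be as in the definition. By \cite[Lemma 3.2]{Zhang} there is $C'$ such that for all $x\in S$ and $y\in Y$ some $x'\in S$ satisfies
$$\|f(x')-y\|\leq K\quad\text{and}\quad\|x-x'\|\leq C'\|f(x)-y\|+C'.$$
Take a free ultrafilter $\mathcal U$ on $\mathbb N$. Let $S'\subset X_{\mathcal U}$ consist of the classes of bounded sequences $(x_n/n)$ with $x_n\in S$, and send such a class to $(f(x_n)/n)_{\mathcal U}$. All additive constants vanish in the limit, so this is a well defined mapping that exhibits $Y_{\mathcal U}$ as a Lipschitz subquotient of $X_{\mathcal U}$. Inequality \eqref{pconvex} passes to $X_{\mathcal U}$. By Theorem \ref{known}(b) and (c), $Y_{\mathcal U}$ is $p$-convex, and so is its subspace $Y$.
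\end{proof}

Now let $Y$ be a separable complete metric space, and fix a countable dense set $D\subset Y$. A \emph{path} is a finite sequence $u=(y_0,\dots,y_n)$ in $D$, $n\geq0$, with $y_i\neq y_{i-1}$. Its endpoint and length are
$$\pi(u)=y_n,\qquad |u|=\sum_{i=1}^nd(y_{i-1},y_i).$$
If $n\geq1$, we put $u^-=(y_0,\dots,y_{n-1})$ and $\ell(u)=d(y_{n-1},y_n)$. We write $a\leq u$ if $a$ is an initial part of $u$, and $(a,u]=\{v:a<v\leq u\}$. The countable set of all paths starting at $y\in D$ is denoted by $\T_y$, and the path $(y)$ is identified with $y$.

\begin{lemma}\label{closure}
Let $X$ be a Banach space, $o\in D$ and $C>0$. Suppose that $\Phi:\T_o\to X$ satisfies
$$\|\Phi(u)-\Phi(u^-)\|\leq C\ell(u)\quad\text{and}\quad d(\pi(u),\pi(v))\leq C\|\Phi(u)-\Phi(v)\|$$
for all $u\neq o$ and all $v$ in $\T_o$. Then $Y$ is a Lipschitz subquotient of $X$.
\end{lemma}

\begin{proof}
The formula $f(\Phi(u))=\pi(u)$ defines a $C$-Lipschitz mapping, which extends to the closure $S$ of $\Phi(\T_o)$. Let $x\in S$, $y\in Y\setminus\{f(x)\}$ and $\eta>0$. Choose $u$ with $\|\Phi(u)-x\|<\eta$, and then $z_i\in D$ with $z_i\to y$ and
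$$d(\pi(u),z_1)+\sum_{i\geq1}d(z_i,z_{i+1})\leq d(\pi(u),y)+\eta.$$
Append $z_1,z_2,\dots$ to $u$, omitting consecutive repetitions. The images of the resulting paths converge to some $x'\in S$ with $f(x')=y$, and
$$\|x-x'\|\leq\eta+C\big(d(f(x),y)+C\eta+\eta\big).$$
For small $\eta$ this is at most $2Cd(f(x),y)$.
\end{proof}

Inequalities such as \eqref{markov} control only averages, whereas Lemma \ref{closure} asks for a bound at every step. We therefore introduce a weaker notion.

\begin{definition}\label{mean}
Let $Z\neq\{0\}$ be a Banach space. We say that $Y$ has a \emph{mean lifting} in $Z$ if there is $L>0$ such that for every $y\in D$ there are a mapping $\Psi_y:\T_y\to Z$ and a set $G_y\subset\T_y$ containing $y$, with the following properties:
\begin{enumerate}
\item[(i)] $d(\pi(u),\pi(v))\leq\|\Psi_y(u)-\Psi_y(v)\|$ for all $u,v\in G_y$;
\item[(ii)] $\sum_{v\in(y,u]}\|\Psi_y(v)-\Psi_y(v^-)\|\leq L|u|$ for all $u\in\T_y$;
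\item[(iii)] $\sum_{v\in(y,u]\setminus G_y}\ell(v)\leq|u|/8$ for all $u\in\T_y$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{tool}
If $Y$ has a mean lifting in $Z$, then $Y$ is a Lipschitz subquotient of $\ell_p(Z)$ for every $1\leq p<\infty$.
\end{theorem}

The idea is to pursue $\Psi$ at bounded speed. Whenever the pursuer falls behind, a new copy of the construction is started in new coordinates and runs until the pursuer catches up. These copies are nested, and only the two innermost ones are allowed to move. The nesting is in the spirit of corona decompositions \cite{DS}, and the delay is measured by Lindley's recursion for a queue \cite{Lindley}.

\begin{proof}
\emph{Step 1: notation.} Put $Z'=Z\oplus_p\R$. Replace $\Psi_y(u)$ by $(\Psi_y(u)-\Psi_y(y),|u|)\in Z'$ and $L$ by $L+1$. Then (i) holds with its left side replaced by the pseudometric
$$\rho(u,v)=\max\big\{d(\pi(u),\pi(v)),\ \big||u|-|v|\big|\big\}.$$
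Note that $\rho(a,u)=|u|-|a|$ when $a\leq u$.

Fix $o\in D$ and let $\T=\T_o$. For $a\leq u$ in $\T$, the part of $u$ from the endpoint of $a$ onwards is a path $u'\in\T_{\pi(a)}$. We put $\Psi^a(u)=\Psi_{\pi(a)}(u')$ and call $u$ \emph{$a$-admissible} if $u'\in G_{\pi(a)}$. Let $K=8L$, and for $u>a$ define
$$w_a(u)=\|\Psi^a(u)-\Psi^a(u^-)\|+K\ell(u)\,\mathbf 1_{\{u\text{ is not $a$-admissible}\}}.$$
By (ii) and (iii),
\begin{equation}\label{work}
\sum_{v\in(a,u]}w_a(v)\leq\frac K4(|u|-|a|).
\end{equation}

\emph{Step 2: the pursuers.} We define numbers $Q_a(u)\geq0$ for all pairs $a\leq u$, by induction on the number of steps from $a$ to $u$. We call $u$ \emph{$a$-good} if $Q_a(u)=0$ and \emph{$a$-bad} otherwise. Put $Q_a(a)=0$. For $u>a$, let $b_a(u)$ be the largest $a$-good path $b$ with $a\leq b<u$, and set
\begin{equation}\label{queue}
Q_a(u)=\max\big\{0,\ Q_a(u^-)+w_a(u)-K\ell(u)\,\mathbf 1_{\{u\text{ is $a$-active}\}}\big\},
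\end{equation}
where \emph{$a$-active} is defined as follows. If $u^-=a$, then $u$ is declared $a$-active, and \eqref{work} shows that $u$ is $a$-good. If $u^->a$, it follows that $b_a(u)>a$, so $Q_{b_a(u)}(u)$ is already defined. In this case $u$ is declared $a$-active if it is $b_a(u)$-good. In both cases,
\begin{equation}\label{active}
u\text{ is $a$-active}\iff u\text{ is $b_a(u)$-good}.
\end{equation}

Define $P_a(u)\in Z'$ by $P_a(a)=0$ and the following rule. If $u$ is not $a$-active, then $P_a(u)=P_a(u^-)$. If it is, move from $P_a(u^-)$ straight towards $\Psi^a(u)$ by the distance $K\ell(u)$, stopping at $\Psi^a(u)$ if it is reached. Thus
\begin{equation}\label{speed}
\|P_a(u)-P_a(u^-)\|\leq K\ell(u)\,\mathbf 1_{\{u\text{ is $a$-active}\}}.
\end{equation}
Induction using \eqref{queue} gives $\|P_a(u)-\Psi^a(u)\|\leq Q_a(u)$. If $u$ is not $a$-admissible, then
$$Q_a(u)\geq\|\Psi^a(u)-\Psi^a(u^-)\|\geq\ell(u)>0.$$
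So $a$-good paths are $a$-admissible, and $P_a=\Psi^a$ on them. Hence
\begin{equation}\label{sep}
\rho(u,v)\leq\|P_a(u)-P_a(v)\|\quad\text{if $u$ and $v$ are $a$-good}.
\end{equation}

\emph{Step 3: half of the length is good.} We claim that for all $a\leq u$,
\begin{equation}\label{half}
\sum_{v\in(a,u],\ v\text{ is $a$-good}}\ell(v)\geq\frac12(|u|-|a|).
\end{equation}
We use induction on the number of steps from $a$ to $u$. The $a$-bad elements of $(a,u]$ split into maximal intervals $(b,c]$, where $b$ is $a$-good and $b>a$. For $v\in(b,c]$ we have $b_a(v)=b$, and the maximum in \eqref{queue} is attained at its second entry. Sum \eqref{queue} over $(b,c]$, and use \eqref{active} and the induction hypothesis for $b\leq c$. This gives
$$0<Q_a(c)\leq\sum_{v\in(b,c]}w_a(v)-\frac K2(|c|-|b|).$$
By \eqref{work}, the numbers $|c|-|b|$ add up to at most $\frac12(|u|-|a|)$, which proves \eqref{half}.

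\emph{Step 4: chains.} For $u\in\T$ put $a_0=o$, and put $a_{i+1}=b_{a_i}(u)$ as long as $u$ is $a_i$-bad. The $a_i$ increase strictly, so the process ends with an $a_m$ for which $u$ is $a_m$-good. Let
$$\C(u)=\{a_0<\dots<a_m\},\qquad\alpha(u)=a_m.$$
If $u\neq o$, then $\alpha(u)<u$. We need two properties.

\smallskip
(A) \emph{If $a_i\in\C(u)$ and $v\in(a_i,u]$, then $\C(v)$ begins with $a_0,\dots,a_i$.}

Indeed, for $j<i$ the path $a_{j+1}$ is $a_j$-good and all of $(a_{j+1},u]$ is $a_j$-bad. So $v$ is $a_j$-bad and $b_{a_j}(v)=a_{j+1}$.

\smallskip
(B) \emph{If $c\in\C(v^-)\setminus\C(v)$, then $v$ is $c$-good and $\alpha(v)<c$.}

Indeed, write $\C(v^-)=\{a_0<\dots<a_m\}$ and $c=a_i$. For $j<m$ we have $Q_{a_j}(v^-)>0$ and $b_{a_j}(v)=a_{j+1}$. Therefore, if $v$ is $a_j$-good, it must be $a_j$-active, and so it is $a_{j+1}$-good. Since $c\notin\C(v)$, there is a least $j<i$ for which $v$ is $a_j$-good. Then $\alpha(v)=a_j<c$, and $v$ is good for $a_{j+1},\dots,a_i$.

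\smallskip
\emph{Step 5: the mapping.} For $u,a\in\T$ define
$$\Theta(u)_a=\sum_{v\in(o,u],\ \alpha(v)=a}\ell(v),\qquad
\Xi(u)_a=\sum_{v\in(o,u],\ a\in\C(v)}\big(P_a(v)-P_a(v^-)\big),$$
and let
$$\Phi(u)=\big(|u|,\Theta(u),\Xi(u)\big)\in\R\oplus_p\ell_p(\T)\oplus_p\ell_p(\T;Z').$$
This space embeds isometrically into $\ell_p(Z)$. By (A) and \eqref{half},
\begin{equation}\label{coords}
\Xi(u)_a=P_a(u)\quad\text{and}\quad\Theta(u)_a\geq\tfrac12(|u|-|a|)\qquad\text{for }a\in\C(u).
\end{equation}
If $\C(u)=\{a_0<\dots<a_m\}$, then \eqref{active} shows that $u$ is not $a_i$-active for $i\leq m-2$. So $\Xi(u)$ and $\Xi(u^-)$ differ in at most two coordinates, and \eqref{speed} yields
$$\|\Phi(u)-\Phi(u^-)\|\leq(2K+2)\ell(u).$$

\emph{Step 6: separation.} Fix $u,v\in\T$ and put $\delta=\|\Phi(u)-\Phi(v)\|$. Say that $a$ \emph{occurs along} $v$ if $a\in\C(v')$ for some $v'\leq v$. If it does not, then $\Theta(v)_a=0$. Consider the elements of $\C(u)\cup\C(v)$ that occur along both $u$ and $v$. They include $o$ and are initial parts of $u$, so there is a largest one, $c$. By symmetry we may assume that $c\in\C(u)$.

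If $u$ is $c$-good, let $u^*=u$. Otherwise let $u^*=b_c(u)$. This is the element of $\C(u)$ following $c$, so it does not occur along $v$, and \eqref{coords} gives $\delta\geq\Theta(u)_{u^*}\geq\frac12(|u|-|u^*|)$. In either case $u^*$ is $c$-good, and by \eqref{speed} and \eqref{coords},
\begin{equation}\label{star}
|u|-|u^*|\leq2\delta,\qquad\|\Xi(u)_c-P_c(u^*)\|\leq2K\delta.
\end{equation}

Suppose first that $c\in\C(v)$. The same construction gives a $c$-good $v^*\leq v$ that satisfies \eqref{star} with $v$ in place of $u$. By \eqref{sep}, $\rho(u^*,v^*)\leq(4K+1)\delta$, and so $\rho(u,v)\leq(4K+5)\delta$.

Suppose now that $c\notin\C(v)$. By (A), the paths $v'\leq v$ with $c\in\C(v')$ form a nonempty interval $(c,v_1]$ with $v_1<v$, and $\Xi(v)_c=P_c(v_1)$. Let $v^*\leq v$ be the successor of $v_1$. By (B), $v^*$ is $c$-good and $a:=\alpha(v^*)<c$. By (A), every $u'\in(c,u]$ has $\alpha(u')\geq c$. Therefore
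$$\Theta(u)_a=\Theta(c)_a\quad\text{and}\quad\Theta(v)_a\geq\Theta(c)_a+\ell(v^*).$$
Thus $\ell(v^*)\leq\delta$, and $\|\Xi(v)_c-P_c(v^*)\|\leq K\delta$. Now \eqref{sep} and \eqref{star} give $\rho(u^*,v^*)\leq(3K+1)\delta$. Moreover,
$$|v|-|v^*|\leq\big||v|-|u|\big|+(|u|-|u^*|)+\rho(u^*,v^*)\leq(3K+4)\delta.$$
Adding up, we get $\rho(u,v)\leq(6K+7)\delta$.

In both cases $d(\pi(u),\pi(v))\leq(6K+7)\delta$, and Lemma \ref{closure} applies.
\end{proof}

In the remaining sections $Y$ is geodesic. For each ordered pair of distinct points of $D$ we fix a geodesic between them, which is the line segment if $Y$ is a Banach space. Each path $u$ then determines a curve $\gamma_u:[0,|u|]\to Y$, parametrized by arc length.

\section{Subquotients and maximal functions}

To lift a curve in $L_q$ we split it, at each point of the measure space, into pieces that move at dyadic speeds. The splitting is the truncation from F.~Riesz's rising sun lemma, and it uses only the past of the curve. The pieces are then weighted with the exponent of the Mazur map. We use the one-sided Hardy--Littlewood inequality: if $1<q<\infty$, $g\in L_q[0,T]$ and $M(t)=\sup_{0\leq s<t}(t-s)^{-1}\int_s^t|g|$, then $\|M\|_q\leq A\|g\|_q$ with $A=q/(q-1)$.

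\begin{theorem}\label{Lq}
Let $1<q<p<\infty$. Then $\ell_q$ is a Lipschitz subquotient of $\ell_p$, and $L_q$ is a Lipschitz subquotient of $L_p$.
\end{theorem}

\begin{proof}
Let $\mu$ be counting measure on $\mathbb N$ or Lebesgue measure on $[0,1]$, and let
$$Y=L_q(\mu),\qquad Z=L_p\big(\mu;\ell_p(\Z\times\{+,-\})\big).$$
Then $\ell_p(Z)$ is isometric to $L_p(\mu)$. By Theorem \ref{tool} it suffices to find a mean lifting of $Y$ in $Z$. Fix a representing function for each element of $D$, and fix $y\in D$.

Let $u\in\T_y$ and $T=|u|$. For each $\omega$ the function $t\mapsto\gamma_u(t)(\omega)$ is piecewise linear. Its derivative $g(t,\omega)$ satisfies $\|g(t,\cdot)\|_q=1$. Suppressing $\omega$, put
$$M(t)=\sup_{0\leq s<t}\frac1{t-s}\int_s^t|g|,\qquad M(0)=0.$$
The maximal inequality and Fubini's theorem give
\begin{equation}\label{HL}
\int_0^T\|M(t)\|_q^q\,dt\leq A^qT.
\end{equation}

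Let $g^\pm$ be the positive and negative parts of $g$, and for $\lambda>0$ define
$$h^\pm(t)=\int_0^tg^\pm,\qquad h^\pm_\lambda(t)=\min_{0\leq s\leq t}\big(h^\pm(s)+\lambda(t-s)\big).$$
Since $h^\pm$ is nondecreasing, $h^\pm_\lambda$ is nondecreasing and $\lambda$-Lipschitz in $t$. It is also nondecreasing in $\lambda$, it satisfies $0\leq h_\lambda^\pm(t)\leq\lambda t$, and it equals $h^\pm(t)$ when $M(t)\leq\lambda$. For $m\in\Z$ let $\varphi_m^\pm=h^\pm_{2^{m+1}}-h^\pm_{2^m}\geq0$. Then
\begin{equation}\label{pieces}
\gamma_u(t)=y+\sum_{m\in\Z}\big(\varphi_m^+(t)-\varphi_m^-(t)\big),\qquad
\varphi_m^\pm(t)=0\ \text{ if }M(t)\leq2^m.
\end{equation}
The derivative of a Lipschitz function vanishes almost everywhere on its zero set. Hence, for almost every $t$,
\begin{equation}\label{deriv}
|\partial_t\varphi_m^\pm(t)|\leq2^{m+1}\mathbf 1_{\{M(t)>2^m\}}.
\end{equation}

Put $\theta=1-q/p$ and $\psi(t)=\big(2^{-m\theta}\varphi_m^\pm(t)\big)_{m,\pm}$. Since $(1-\theta)p=q$, \eqref{deriv} gives
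$$\sum_{m,\pm}\big|2^{-m\theta}\partial_t\varphi_m^\pm(t)\big|^p\leq2^{p+1}\sum_{2^m<M(t)}2^{mq}\leq8^pM(t)^q.$$
By Minkowski's inequality, $\|\psi(t)-\psi(s)\|_Z\leq8\int_s^t\|M(\tau)\|_q^{q/p}\,d\tau$ for $s<t$. As $\psi(0)=0$, it follows from \eqref{HL} and H\"older's inequality that $\psi$ is a curve in $Z$ of length at most $8A^{q/p}T$.

Both $\psi(t)$ and $M(t)$ depend only on $\gamma_u|_{[0,t]}$. Define
$$\Psi(u)=\psi(|u|),\qquad M_u=M(|u|),\qquad G_y=\{u\in\T_y:\|M_u\|_q^q\leq8A^q\}.$$
The length estimate is condition (ii) of Definition \ref{mean} for $\Psi$.

To check (iii), let $v\in(y,u]$ and $|v^-|<t<|v|$. On $(|v^-|,|v|)$ the function $|g|$ is constant in time, with value at most $M(t)$. So every average of $|g|$ over an interval ending at $|v|$ is at most $M(t)$, that is, $M_v\leq M(t)$. By \eqref{HL},
$$\sum_{v\in(y,u]}\ell(v)\|M_v\|_q^q\leq A^q|u|,$$
and (iii) follows.

Finally let $u,v\in G_y$ and $V=\max\{M_u,M_v\}$. By \eqref{pieces}, only the indices with $2^m<V(\omega)$ contribute to $\pi(u)(\omega)-\pi(v)(\omega)$. Therefore
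$$|\pi(u)(\omega)-\pi(v)(\omega)|\leq\frac{2V(\omega)^\theta}{1-2^{-\theta}}\,\|\Psi(u)(\omega)-\Psi(v)(\omega)\|_{\ell_p}.$$
We have $1/q=\theta/q+1/p$ and $\|V\|_q^q\leq16A^q$. H\"older's inequality thus gives
$$\|\pi(u)-\pi(v)\|_q\leq C\|\Psi(u)-\Psi(v)\|_Z,\qquad C=\frac{2(16A^q)^{\theta/q}}{1-2^{-\theta}}.$$
So $\Psi_y=C\Psi$ and $G_y$ satisfy (i)--(iii), with a constant that does not depend on $y$.
\end{proof}

The case $p=2$ shows that the rigidity of quotients of Hilbert space is lost on subsets.

\begin{corollary}\label{hilbert}
For $1<q\leq2$, the space $L_q$ is a Lipschitz subquotient of $\ell_2$.
\end{corollary}

Together with the known obstructions we obtain the complete picture in both scales.

\begin{corollary}
Let $1<p,q<\infty$. The following statements hold for Lipschitz subquotients and for coarse subquotients.
\begin{enumerate}
\item[(a)] $\ell_q$ is a subquotient of $\ell_p$ if and only if $q\leq p$.
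\item[(b)] $L_q$ is a subquotient of $L_p$ if and only if $q\leq\max\{p,2\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows from Theorems \ref{Lq} and \ref{known}(d). In (b), the case $q\leq p$ is Theorem \ref{Lq}. The case $q\leq2$ follows from Corollary \ref{hilbert}, because $\ell_2$ embeds into $L_p$. If $q>\max\{p,2\}$, then $L_q$ is not $\max\{p,2\}$-convex, and Proposition \ref{ultra} applies.
\end{proof}

\section{Subquotients and Markov convexity}

We now turn to spaces without coordinates. We bound the opening of each fork by a sum of contributions, one from each scale, and we give each contribution a coordinate of its own. Coordinates attached to the vertices of a tree are familiar from \cite{Bourgain,Matousek,LNP}.

A \emph{dyadic interval} is a set $I=[j2^k,(j+1)2^k)$ with $j,k\in\Z$. Its length is $|I|$ and its right endpoint is $s_I$. For $t\in\R$ and $k\in\Z$ put
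$$s_k(t)=\big(\lfloor2^{-k}t\rfloor-1\big)2^k,\qquad I_k(t)=[s_k(t)-2^k,\ s_k(t)).$$
Then
\begin{equation}\label{grid}
2^k\leq t-s_k(t)<2^{k+1},\qquad s_k(t)-s_{k+1}(t)\in\{2^k,2^{k+1}\}.
\end{equation}

\begin{definition}
Let $y\in D$ and $\Gamma\subset\T_y$. A \emph{fork gauge} on $\Gamma$ is a family of numbers $\beta(u,I)\in[0,8]$, indexed by $u\in\Gamma$ and the dyadic intervals $I\subset[0,|u|]$, with two properties.
\begin{enumerate}
\item[(F1)] If $\gamma_u=\gamma_v$ on $[0,s_I]$, then $\beta(u,I)=\beta(v,I)$.
\item[(F2)] If $0\leq w\leq t\leq\min\{|u|,|v|\}$ and $\gamma_u=\gamma_v$ on $[0,w]$, then
$$d(\gamma_u(t),\gamma_v(t))\leq\sum_{k:\ s_k(t)>w}2^k\big(\beta(u,I_k(t))+\beta(v,I_k(t))\big).$$
\end{enumerate}
For $r\geq1$ put $c_r(\beta,u)=\sum_{I\subset[0,|u|]}\beta(u,I)^r|I|$. We say that $Y$ has \emph{fork gauges of exponent $r$} if there is $B$ such that each $\T_y$ carries a fork gauge with $c_r(\beta,u)\leq B|u|$ for all $u\in\T_y$.
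\end{definition}

\begin{lemma}\label{gauge}
If $Y$ has fork gauges of exponent $r$ and $r<q<\infty$, then $Y$ is a Lipschitz subquotient of $\ell_q$.
\end{lemma}

\begin{proof}
By Theorem \ref{tool} it suffices to find a mean lifting in $\ell_q$. Fix $y$, and take $G_y=\T_y$, so that (iii) is trivial. We use one coordinate for each of the countably many pairs $(I,\gamma_u|_{[0,s_I]})$, and one extra coordinate.

For $u\in\T_y$ and $0\leq t\leq|u|$, define a vector $\psi_u(t)$ as follows. Its extra coordinate is $t$. For each $I\subset[0,|u|]$, its coordinate at $(I,\gamma_u|_{[0,s_I]})$ is
$$\beta(u,I)^{r/q}\min\{(t-s_I)^+,|I|\}.$$
All other coordinates are $0$. Put $\Psi(u)=\psi_u(|u|)$. By (F1), $\Psi(v)=\psi_u(|v|)$ for $v\leq u$. By the inequalities of Minkowski and H\"older, $\psi_u$ is a curve in $\ell_q$ of length at most
$$\int_0^{|u|}\Big(1+\sum_I\beta(u,I)^r\,\mathbf 1_{(s_I,s_I+|I|)}(t)\Big)^{1/q}dt\leq(1+B)^{1/q}|u|.$$
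This gives (ii).

Let $u,v\in\T_y$ with $t:=|u|\leq|v|$, and put $\delta=\|\Psi(u)-\Psi(v)\|$. Let $w\leq t$ be maximal with $\gamma_u=\gamma_v$ on $[0,w]$. If $s_k(t)>w$, then $\gamma_u$ and $\gamma_v$ have different restrictions to $[0,s_k(t)]$, so they use different coordinates for $I_k(t)$. By \eqref{grid}, both coordinates have reached their final values at time $t$. Hence $\beta^{r/q}2^k\leq\delta$, where $\beta$ stands for either $\beta(u,I_k(t))$ or $\beta(v,I_k(t))$. Consequently
$$2^k\beta\leq\min\big\{8\cdot2^k,\ \delta^{q/r}2^{-k(q/r-1)}\big\}.$$
Use the first bound when $2^k\leq\delta$ and the second when $2^k>\delta$. Since $q>r$, both sums are geometric, and (F2) gives $d(\gamma_u(t),\gamma_v(t))\leq C\delta$ with $C$ depending only on $q/r$. Also $|v|-|u|\leq\delta$. Thus $d(\pi(u),\pi(v))\leq(C+1)\delta$, and $(C+1)\Psi$ satisfies (i).
\end{proof}

In the next two lemmas each $\gamma_u$ is extended to $\R$ by making it constant on $(-\infty,0]$ and on $[|u|,\infty)$. In both we verify (F2) in the same way. Suppose that $Y$ lies isometrically in a Banach space, and that for a fixed $t$ we have vectors $z_k(u)$, $k\in\Z$, such that
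\begin{equation}\label{forecast}
\begin{gathered}
z_k(u)\text{ depends only on }\gamma_u|_{(-\infty,s_k(t)]},\qquad\lim_{k\to-\infty}z_k(u)=\gamma_u(t),\\
\|z_k(u)-z_{k+1}(u)\|\leq2^k\beta(u,I_k(t))\quad\text{whenever }s_k(t)>0.
\end{gathered}
\end{equation}
Then (F2) holds at $t$. Indeed, if $w<t$ and $k_0$ is the least $k$ with $s_k(t)\leq w$, then $z_{k_0}(u)=z_{k_0}(v)$, and we sum the increments over $k<k_0$.

For Banach spaces we take $z_k$ to be a linear extrapolation. The estimate is a form of Pisier's martingale inequality \cite{Pisier}.

\begin{lemma}\label{banach}
A separable Banach space whose norm satisfies \eqref{pconvex} has fork gauges of exponent $p$.
\end{lemma}

\begin{proof}
Fix $u$ and write $\gamma=\gamma_u$. For a dyadic interval $I$, let $a_I$ be the average of $\gamma'$ over $I$, so that $\|a_I\|\leq1$. Let $\beta(u,I)$ be $4$ times the diameter of
$$\{a_J:\ J=I-i|I|,\ i=0,1,2,3\}.$$
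Then $\beta\leq8$ and (F1) holds.

Fix $t$, and put $z_k=\gamma(s_k(t))+(t-s_k(t))a_{I_k(t)}$. Write $s=s_k(t)$ and $s'=s_{k+1}(t)$, and let $\bar a$ be the average of $\gamma'$ over $[s',s)$. Then
$$z_k-z_{k+1}=(s-s')(\bar a-a_{I_{k+1}(t)})+(t-s)(a_{I_k(t)}-a_{I_{k+1}(t)}).$$
By \eqref{grid}, both coefficients are at most $2^{k+1}$. The three averages that appear lie in the convex hull of the four vectors that define $\beta(u,I_k(t))$. So \eqref{forecast} holds, and $\beta$ is a fork gauge.

Let $\hat I$ be the dyadic parent of $I$. With sums over all dyadic intervals of length $2^k$, put
$$N_k=\sum|I|\,\|a_I\|^p,\quad E_k^p=\sum|I|\,\|a_I-a_{\hat I}\|^p,\quad\Delta_k^p=\sum|I|\,\|a_I-a_{I-|I|}\|^p.$$
Jensen's inequality gives $N_k\leq|u|$, and \eqref{pconvex} gives $N_{k+1}+K^{-p}E_k^p\leq N_k$. Hence $\sum_kE_k^p\leq K^p|u|$.

For $J=I-|I|$ we have
$$a_I-a_J=(a_I-a_{\hat I})-(a_J-a_{\hat J})+(a_{\hat I}-a_{\hat J}).$$
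The last term vanishes unless $I$ is the left half of $\hat I$, in which case $\hat J=\hat I-|\hat I|$. By Minkowski's inequality, $\Delta_k\leq2E_k+2^{-1/p}\Delta_{k+1}$. Since $\Delta_k\leq2|u|^{1/p}$ for all $k$, iteration gives $\Delta_k\leq2\sum_{i\geq0}2^{-i/p}E_{k+i}$. Therefore
$$c_p(\beta,u)\leq12^p\sum_k\Delta_k^p\leq\Big(\frac{24K}{1-2^{-1/p}}\Big)^p|u|.\qedhere$$
\end{proof}

In a metric space there is no extrapolation. We use instead a conditional expectation along a random path, and then remove the randomness by a separation argument.

\begin{lemma}\label{metric}
A separable complete geodesic space that is Markov $p$-convex has fork gauges of exponent $p+1$.
\end{lemma}

\begin{proof}
Regard $Y$ as a subset of $\ell_\infty$. Let $\Pi$ be the constant in \eqref{markov} and $B=16^{p+1}\Pi^p$. Fix $y\in D$ and a finite set $\Gamma\subset\T_y$.

\emph{Step 1: a random path.} Let $U$ be a random element of $\Gamma$ that takes each value with positive probability. We construct a fork gauge on $\Gamma$ with
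\begin{equation}\label{average}
\E\,c_{p+1}(\beta,U)\leq B\,\E|U|.
\end{equation}
Put $X_t=\gamma_U(t)$. Let $\mathcal F_s$ be generated by $(X_\tau)_{\tau\leq s}$, and let $m_s(t)=\E[X_t\mid\mathcal F_s]$, regarded as a function on $\Gamma$. All curves are $1$-Lipschitz. So $m_s(t)$ is $1$-Lipschitz in $t$, and $\|m_s(t)-X_s\|\leq t-s$ for $t\geq s$.

Let $I\subset[0,\infty)$ be dyadic of length $2^k$, and let $J_I=I+2|I|$. For $t\in J_I$ we have $I_k(t)=I$, and $s':=s_{k+1}(t)$ does not depend on $t$. Define
$$\phi_I(t)=\|m_{s_I}(t)-m_{s'}(t)\|,\qquad\beta(\cdot,I)=|I|^{-1}\sup_{t\in J_I}\phi_I(t).$$
Since $\phi_I(t)\leq2(t-s')\leq8|I|$, we have $\beta\leq8$. Property (F1) is clear, and \eqref{forecast} holds with $z_k=m_{s_k(t)}(t)$. Thus $\beta$ is a fork gauge on $\Gamma$.

The function $\phi_I$ is $2$-Lipschitz. So it is at least $\beta|I|/2$ on a subinterval of $J_I$ of length $\beta|I|/16$, and
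\begin{equation}\label{spike}
\beta(\cdot,I)^{p+1}|I|\leq2^{p+4}|I|^{-p}\int_{J_I}\phi_I(t)^p\,dt.
\end{equation}
Let $\tilde X(s)$ be a copy of $X$ that is conditionally independent of $X$ given $\mathcal F_s$ and agrees with it up to time $s$. For $t\in J_I$ the time $s''=t-2^{k+2}$ precedes both $s'$ and $s_I$. Subtracting $m_{s''}(t)$ from both terms in $\phi_I(t)$ and using Jensen's inequality, we get
\begin{equation}\label{jensen}
\E\,\phi_I(t)^p\leq2^p\,\E\|X_t-m_{s''}(t)\|^p\leq2^p\,\E\,d\big(X_t,\tilde X_t(t-2^{k+2})\big)^p.
\end{equation}

For $n\in\mathbb N$, apply \eqref{markov} to the chain whose state at time $j$ is the curve $X|_{(-\infty,j2^{-n}]}$, with $g$ its last point. The right side is at most $\Pi^p2^{-n(p-1)}\E|U|$. Substituting $i=k+2+n$ gives
$$\sum_{k\geq-n-2}2^{-(k+2)p}\,2^{-n}\sum_{t\in2^{-n}\Z}\E\,d\big(X_t,\tilde X_t(t-2^{k+2})\big)^p\leq\Pi^p\,\E|U|.$$
The intervals $J_I$ of a given length are disjoint. So for any finite family of intervals $I$ and all large $n$, \eqref{jensen} yields
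$$\sum_I|I|^{-p}\,2^{-n}\sum_{t\in J_I\cap2^{-n}\Z}\E\,\phi_I(t)^p\leq8^p\,\Pi^p\,\E|U|.$$
As $n\to\infty$ the Riemann sums converge to the integrals in \eqref{spike}. This proves \eqref{average}.

\emph{Step 2: all paths at once.} The fork gauges on $\Gamma$ form a convex set. It is compact for pointwise convergence, because the series in (F2) is dominated by a convergent geometric series. Each function $c_{p+1}(\cdot,u)$ is convex and lower semicontinuous. Let $\mathcal A$ be the set of $x\in\R^\Gamma$ for which some fork gauge satisfies
$$c_{p+1}(\beta,u)-B|u|\leq x_u\qquad\text{for all }u\in\Gamma.$$
Then $\mathcal A$ is closed, convex, bounded below and stable under increasing coordinates. It is nonempty by Step 1.

If $0\notin\mathcal A$, there is $\nu\in\R^\Gamma$ with $\inf_{x\in\mathcal A}\sum_u\nu_ux_u>0$, and necessarily $\nu\geq0$. Since $\mathcal A$ is bounded below, we may perturb and normalize $\nu$ so that it is a strictly positive probability vector. This contradicts \eqref{average} for $U$ with law $\nu$. So there is a fork gauge on $\Gamma$ with $c_{p+1}(\beta,u)\leq B|u|$ for all $u\in\Gamma$.

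Finally, let $\Gamma$ increase to $\T_y$ and pass to a pointwise convergent subsequence of these gauges. The limit is a fork gauge on $\T_y$, and it satisfies the same bound by Fatou's lemma.
\end{proof}

Lemmas \ref{gauge}, \ref{banach} and \ref{metric} together give the main result of this section.

\begin{theorem}\label{main}\mbox{}
\begin{enumerate}
\item[(a)] A separable $p$-convex Banach space is a Lipschitz subquotient of $\ell_q$ for every finite $q>p$.
\item[(b)] A separable complete geodesic space that is Markov $p$-convex is a Lipschitz subquotient of $\ell_q$ for every finite $q>p+1$.
\end{enumerate}
\end{theorem}

Thus the obstruction found by Mendel and Naor is the only one, as long as the exponent is not prescribed.

\begin{corollary}
A separable complete geodesic space is a Lipschitz subquotient of $\ell_q$ for some $1<q<\infty$ if and only if it is Markov $p$-convex for some $p<\infty$.
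\end{corollary}

\begin{proof}
Combine Theorem \ref{main}(b) with Theorem \ref{known}(b) and (c).
\end{proof}

For example, the Heisenberg group with its Carnot--Carath\'eodory metric is Markov $4$-convex \cite{Li}, so it is a Lipschitz subquotient of $\ell_q$ for all $q>5$. For Banach spaces we also identify the critical exponent.

\begin{corollary}
For a separable Banach space $Y$ the following are equivalent:
\begin{enumerate}
\item[(a)] $Y$ is super-reflexive;
\item[(b)] $Y$ is a Lipschitz subquotient of $\ell_q$ for some $1<q<\infty$;
\item[(c)] $Y$ is a coarse subquotient of $\ell_q$ for some $1<q<\infty$.
\end{enumerate}
In that case the infimum of the admissible $q\geq2$, in either (b) or (c), equals the infimum of those $p$ for which $Y$ is $p$-convex.
\end{corollary}

\begin{proof}
If $Y$ is $p$-convex, then (b), and hence (c), holds for every $q>p$ by Theorem \ref{main}(a). If (c) holds for $q$, then $Y$ is $\max\{q,2\}$-convex by Proposition \ref{ultra}. Now apply Theorem \ref{known}(a).
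\end{proof}

\begin{remark}
We do not know whether $q=p$ is allowed in Theorem \ref{main}(a). In particular, we have not shown that every separable $2$-convex Banach space is a Lipschitz subquotient of $\ell_2$, although Corollary \ref{hilbert} gives this for $L_q$, $1<q\leq2$. Nor do we claim that the exponent $p+1$ in Theorem \ref{main}(b) is optimal.
\end{remark}

\end{document}
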